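\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\newcommand{\cL}{\mathcal L}
\newcommand{\bP}{\mathbf P}
\newcommand{\bE}{\mathbf E}
\newcommand{\bQ}{\mathbf Q}
\newcommand{\R}{\mathbb R}
\newcommand{\1}{\mathbf 1}
\newcommand{\up}{\overline\phi}
\newcommand{\lo}{\underline\phi}
\newcommand{\hq}{\widehat q}

\begin{document}
\title{\bf On the speed of branching random walk with selection in a time-inhomogeneous random environment}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent\textbf{Abstract}: We consider a branching random walk with Gaussian displacements whose offspring laws form an i.i.d.\ environment in time, and we keep only the $N$ rightmost particles of each generation. We prove that the population moves at speed
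\[
v_N=\vartheta-\frac{\gamma_\sigma}{\vartheta\,\big(\log N+(1+2\alpha+o(1))\log\log N\big)^2}.
\]
Here $\vartheta$ is the speed without selection, $\gamma_\sigma$ is the constant that determines the critical barrier of Lv and Hong, and $\alpha$ is an entropy exponent of Brownian motion above a Brownian wall. In a constant environment $1+2\alpha=3$, the coefficient predicted by Brunet, Derrida, Mueller and Munier. Disorder changes this value: $1+2\alpha$ is strictly decreasing in the strength of the disorder and tends to $1$. The coefficient of the logarithmic delay without selection is known to move in the opposite direction.

\section{Introduction}
\subsection{Description of the model}

The environment is an i.i.d.\ sequence $\cL=(\cL_t)_{t\ge1}$ of random probability measures on $\{1,2,\dots\}$. Given $\cL$ and an integer $N$, a population evolves on $\R$ as follows.

(1) Generation $0$ consists of $N$ particles at the origin.

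(2) Each particle of generation $t-1$ is replaced by a random number of children with law $\cL_t$. Each child is displaced from its parent by a standard normal variable. All these variables are independent.

(3) The $N$ rightmost children form generation $t$, and the others are removed.

Without step (3) this is a \emph{branching random walk in a time-inhomogeneous random environment} (BRWre). With step (3) we call it the $N$-BRWre. We write $V(u)$ for the position of a particle $u$, $|u|$ for its generation and $u_s$ for its ancestor in generation $s$. The quenched law is $\bP_\cL$ and the annealed law is $\bP$, with expectations $\bE_\cL$ and $\bE$. If $\cL_1$ is deterministic, we obtain the branching random walk (BRW) and the $N$-BRW.

\subsection{The barrier problem and the selection problem of BRW}

The barrier problem asks how closely a line of descent can follow the front of a BRW. Jaffuel \cite{J} found the critical barrier, which lies at distance of order $t^{1/3}$ from the front. Gantert, Hu and Shi \cite{GHS} estimated the survival probability for a nearly critical linear barrier.

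A main motivation for this work is the selection problem, in which the population creates its own barrier. Brunet and Derrida \cite{BD} predicted that selection lowers the speed by an explicit multiple of $(\log N)^{-2}$. B\'erard and Gou\'er\'e \cite{BG} proved this using \cite{GHS}, and Mallein \cite{M17} treated growing populations. Brunet, Derrida, Mueller and Munier \cite{BDMM06} refined the prediction: $\log N$ should be replaced by $\log N+3\log\log N$, where the coefficient $3$ does not depend on the details of the model. For branching Brownian motion, this length appears in the work of Berestycki, Berestycki and Schweinsberg \cite{BBS} on absorption. Maillard \cite{Ma} showed that it describes the system with selection on the time scale $(\log N)^3$, for a particular initial condition.

\subsection{The extremal displacement and the barrier problem of BRWre}

The effect of the environment is measured by one number $\beta\ge0$, defined in \eqref{par}. Mallein and Mi{\l}o\'s \cite{MM19} showed that the coefficient $3/2$ in the logarithmic delay of the front becomes $\frac12+2\gamma^*(\beta)$. Here $\gamma^*(\beta)$ is the almost sure persistence exponent of Brownian motion above a Brownian wall \cite{MM18}, and $\gamma^*(\beta)>\frac12$ for $\beta>0$. Kriechbaum \cite{K} proved tightness of the recentred maximum for Gaussian displacements.

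Lv and Hong \cite{LH} determined the critical barrier of the BRWre. Their answer involves a constant $\gamma_\sigma$ coming from the quenched small deviation principle of \cite{Lv,LHsd}. Nearly critical linear barriers were treated in \cite{LH24}. These results concern the leading order, and we know of no earlier result on the speed of the $N$-BRWre.

We determine this speed up to and including the $\log\log N$ term. The first correction is governed by $\gamma_\sigma$. The second involves a further exponent, different from $\gamma^*$.

Several ideas come from earlier work. The monotone coupling is from \cite{BG}, and our use of the population bound in the upper estimate is in the spirit of the counting arguments of \cite{BG,P}. The strip and the time scale $(\log N)^3$ are those of \cite{BDMM06,BBS,Ma}. The subadditivity argument for the wall follows \cite{MM18}. We measure the roughness of the environment by the taut string energy of \cite{LS}.

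\subsection{Structure of this paper}

Section 2 contains the assumptions and the main result. Section 3 recalls the many-to-one formula and the coupling. Section 4 studies the associated walk in a corridor. There we sharpen the small deviation principle and identify the times at which the walk approaches the walls. The propositions of Section 2 are proved in Section 5, which does not use Section 4. The main theorem is proved in Section 6.

\section{Basic assumptions and Main results}
\subsection{Notations and assumptions}

Let $m_t\ge1$ be the mean of $\cL_t$. The log-Laplace transform of generation $t$ is $\kappa_t(\theta)=\log m_t+\theta^2/2$. We always assume the following.

\smallskip
Condition 1. \emph{$\bE\log m_1>0$.}

Condition 2. \emph{There is a constant $C_0$ such that $\sum_j j^2\cL_1(j)\le C_0$ almost surely.}
\smallskip

\noindent Put
\begin{equation}\label{par}
\vartheta=\sigma_Q=\sqrt{2\bE\log m_1},\qquad \sigma_A^2=\mathrm{Var}(\log m_1),\qquad \beta=\sigma_A/\sigma_Q .
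\end{equation}
These are the parameters of \cite{LH} for our model, and $\vartheta$ is also the speed of the BRWre.

Let $B$ and $W$ be independent standard Brownian motions. By \cite[Theorem 2.1]{Lv}, the limit
\begin{equation}\label{gam}
\gamma(\beta)=-\lim_{t\to\infty}\frac1t\log\bP\big(|B_s+\beta W_s|\le\tfrac12\ \ \forall s\le t\,\big|\,W\big)
\end{equation}
exists almost surely and is a constant in $(0,\infty)$, with $\gamma(0)=\pi^2/2$. Set $\gamma_\sigma=\sigma_Q^2\gamma(\beta)$. For a single wall we write
\[
p(s,t)=\bP\big(B_u+\beta W_u\ge0\ \ \forall u\in[s,t]\,\big|\,W\big).
\]

\begin{prop}\label{speed}
The position of the rightmost particle in generation $t$ of the $N$-BRWre, divided by $t$, converges almost surely and in $L^1$ to a constant $v_N$.
\end{prop}

\begin{prop}\label{expo}
{\rm(i)} For every $k>0$ the limit
\[
\psi(k)=-\lim_{t\to\infty}\frac{\log\bE[p(1,t)^k]}{\log t}
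\]
exists. The function $\psi$ is concave and differentiable at $1$, and $\psi(1)=\frac12$.

{\rm(ii)} The exponent $\alpha=\alpha(\beta):=2\psi'(1)$ is strictly decreasing in $\beta\ge0$ and tends to $0$ as $\beta\to\infty$. Moreover,
\[
\frac1{1+\beta^2}\le\alpha(\beta)\le1-\frac2\pi\,\frac{\beta^2}{1+\beta^2}.
\]
\end{prop}

\begin{ex}
In each generation, let a fair coin decide whether all particles have one child or all have $d\ge2$ children. Then $\vartheta^2=\log d$ and $\beta^2=\frac14\log d$. So Conditions 1 and 2 allow arbitrarily large $\beta$.
\end{ex}

\subsection{Main results}

\begin{thm}[speed under selection]\label{main}
Under Conditions 1 and 2, as $N\to\infty$,
\[
v_N=\vartheta-\frac{\gamma_\sigma}{\vartheta(\log N)^2}+\big(1+2\alpha(\beta)+o(1)\big)\,\frac{2\gamma_\sigma}{\vartheta}\,\frac{\log\log N}{(\log N)^3}.
\]
The coefficient $1+2\alpha(\beta)$ equals $3$ if $m_1$ is deterministic, and lies in $(1,3)$ otherwise.
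\end{thm}

\begin{remark}
For $\beta=0$ this is the formula predicted in \cite{BDMM06}. Our subject is the case $\beta>0$. In a constant environment the coefficient $3$ is twice the coefficient of the logarithmic delay. By \cite{MM19} one might therefore expect $1+4\gamma^*(\beta)>3$ in general. Theorem \ref{main} shows that this guess is wrong for every $\beta>0$, even in the direction of the change.
\end{remark}

\begin{remark}
Here is the mechanism, stated informally. The population lives in a strip of width about $L=\log N$, and the walls matter only at the times when a surviving lineage comes close to them. In a random environment these times are exceptional: there are about $L^{2\alpha}$ of them in $L^2$ generations. At such a time, a walk started at the wall escapes to the bulk with probability about $L^{-\alpha}$, both forwards and backwards in time. Hence one particle at the right wall can influence the whole population once that wall is moved out by $\alpha\log L$. The number of particles at the left wall reaches $N$ once that wall is moved out by $(1+\alpha)\log L$.
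\end{remark}

\begin{remark}
An integrable mean displacement depending on the environment translates whole generations and only adds its expectation to $v_N$. The proof does use that the displacements are Gaussian with a fixed variance. We do not treat the general point processes of \cite{LH}, and we have no closed formula for $\gamma$ or $\alpha$.
\end{remark}

Below, $c$ and $C$ are positive constants that do not depend on $N$, and $N$ is large.

\section{The many-to-one formula and the monotone coupling}

From now on positions are measured by $X(u)=\vartheta V(u)-\sum_{t\le|u|}\kappa_t(\vartheta)$. This does not change the order within a generation. Define
\[
M_t=\sum_{s=1}^t\big(\vartheta^2/2-\log m_s\big).
\]
This is a centred random walk with bounded steps of variance $\sigma_A^2$. We extend it to negative times by independent steps, and to real times by linear interpolation.

For a path $w$, the \emph{walk driven by $w$} is the process $T$ with independent increments $T_t-T_{t-1}\sim\mathcal N(w_t-w_{t-1},\vartheta^2)$.

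\begin{lem}[Many-to-one]\label{mto}
Start the BRWre from one particle at $x$ at time $s$. Let $T$ be driven by $M$, with $T_s=x$. For $t>s$ and measurable $f\ge0$,
\[
\bE_\cL\sum_{|u|=t}e^{X(u)}f\big(X(u_i),\,s<i\le t\big)=e^x\,\bE_\cL f(T_i,\,s<i\le t).
\]
\end{lem}
\begin{proof}
The mean measure of the displacements in generation $t$ is $m_t\,\mathcal N(-\kappa_t(\vartheta),\vartheta^2)(dy)$. Multiplying it by $e^y$ gives $\mathcal N(M_t-M_{t-1},\vartheta^2)(dy)$. Now iterate.
\end{proof}

\begin{lem}\label{mtt}
Fix intervals $I_t$. Let $\mathsf n_{s,t}(x,dy)$ be the mean measure of the time-$t$ descendants of a particle at $(s,x)$ whose lineage lies in $I_i$ for $s<i\le t$. Start the BRWre from one particle at time $0$, and let $\mathbf X(u)$ be the trajectory of $u$. For $t\le h$ and $g\ge0$,
\[
\bE_\cL\sum_{|u|=h}\sum_v g(\mathbf X(u),X(v))\le C_0\,\bE_\cL\sum_{|u|=h}\sum_{s<t}\int g(\mathbf X(u),y)\,\mathsf n_{s,t}(X(u_s),dy),
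\]
where $v\ne u_t$ runs over the particles of generation $t$ whose lineage stays in the intervals.
\end{lem}
\begin{proof}
Split according to the generation $s$ of the last common ancestor. On average it has at most $C_0\le C_0m_{s+1}^2$ ordered pairs of children. The two children have independent displacements and subtrees.
\end{proof}

For configurations of at most $N$ particles, write $\xi\preceq\xi'$ if, for each $i$, the $i$-th largest point of $\xi$ is at most that of $\xi'$. Missing points are placed at $-\infty$.

\begin{lem}\label{coup}
Consider a system started from $\xi\preceq\xi'$ that branches as the BRWre and keeps at most $N$ children at each step, chosen by any rule. Under $\bP_\cL$ it can be coupled with the $N$-BRWre started from $\xi'$ so that the order holds at all times.
\end{lem}
\begin{proof}
Let the $i$-th largest particles of the two systems use the same offspring number and the same displacements. The children are then ordered, and keeping the $N$ rightmost is the maximal choice.
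\end{proof}

\section{Small deviation estimates for the associated random walk}
\subsection{The walk in a corridor and a sharp small deviation estimate}

Put
\[
L=\log N,\quad n=2\lfloor L^2/2\rfloor,\quad J=\lfloor L\rfloor,\quad H=Jn,\quad D=[0.4L,0.6L],\quad D'=[0.4L,0.5L].
\]
\emph{Block $k$} is the set of integer times in $(kn,(k+1)n]$. A \emph{corridor} is a sequence of intervals $I_t=[b_t,r_t]$ with $|b_t|,|r_t-L|\le L/100$. A \emph{strip} is a constant corridor.

Given $w$ and $I$, let $q_{s,t}(x,y)$ be the density of $T_t$ on the event $\{T_i\in I_i,\ s<i\le t\}$, when $T_s=x$. Let $q_{s,t}(x,A)$ be its integral over $A$, with $q_{t,t}(x,\R)=1$. Write $q^\circ$ for the kernel with $I_t=[L/4,3L/4]$. Set $Q_{i,j}=q_{in,jn}$ and, for $i<j$,
\[
\up_{i,j}=\log\sup_{x\in[-L,2L]}Q_{i,j}(x,\R),\qquad \lo_{i,j}=\log\inf_{x\in D}Q_{i,j}(x,D').
\]
Both are $0$ for $i=j$. By the Markov property, $\up$ is subadditive and $\lo$ is superadditive. For $x\in D$, let $\bQ_x$ be the law of $T$ started from $T_0=x$, conditioned to stay in $I$ until time $H$ and to end in $D'$.

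We use three classical facts.
\begin{itemize}
\item[(P)] Marginals of log-concave functions are log-concave \cite{Pr}.
\item[(F)] Condition a Gaussian walk, pinned at one or both ends, to lie in given intervals. Its density is log-supermodular. So it satisfies the FKG inequality, and it is stochastically increasing in the pinned values and in the endpoints of the intervals \cite{KR}.
\item[(K)] For each $h\ge2$, $M$ and $W$ can be coupled so that $\bP(\sup_{0\le t\le h}|M_t-\sigma_AW_t|>C\log h+x)\le Ce^{-cx}$ for all $x\ge0$ \cite{KMT}.
\end{itemize}

For an interval $A$ of integer times define
\[
e(w,A)=1+\min\Big\{\sum_{t-1,t\in A}(f_t-f_{t-1})^2:\ |f-w|\le L/100\text{ on }A\Big\}.
\]
We call the sum the energy of $f$, and we put $e_k=e(w,[(k-2)n,(k+2)n])$. By the Cauchy--Schwarz inequality, $w$ oscillates by at most $CL\sqrt{e(w,A)}$ on any $A$ of length at most $4n$.

\begin{lem}\label{tail}
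Let $w$ have independent increments, each with the law of $M_1$ or with law $\mathcal N(0,\sigma_A^2)$. Then $\bP(e_k>x)\le Ce^{-c\sqrt x}$ for all $x>0$.
\end{lem}

\begin{lem}\label{har}
Let $I$ be a corridor and $z,z'\in D$.

{\rm(a)} Let $\mathsf e=e(w,[t-n,t+n])$. For $s\le t-n$, $u\ge t+n$, $x\in[-L,2L]$ and $y\in\R$,
\[
q_{s,u}(x,y)\le e^{C\mathsf e}L\,q_{s,t}(x,z)\,q_{t,u}(z,y).
\]

{\rm(b)} With $\mathsf e=e(w,[t,t+n])$ we have $q^\circ_{t,t+n}(z,z')\ge e^{-C\mathsf e}/L$.

Both bounds hold with the same $\mathsf e$ for any driving path that is within $L/100$ of $w$ on the given interval, up to an additive constant.
\end{lem}

\begin{cor}\label{glue}
For every corridor the following hold.

{\rm(i)} $\lo_{k,k+1}\ge-Ce_k$ and $0\le\up_{i,j}-\lo_{i,j}\le C(e_i+e_j)$.

{\rm(ii)} For $0\le k<J$ and $d>0$, the $\bQ_x$-probability that $T_t$ is within $d$ of an endpoint of $I_t$ at some time $t$ of block $k$ is at most $Ce_kd/L$.

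{\rm(iii)} Moving the endpoints of a strip by at most $d$ changes $\up_{0,J}$ by at most $C(1+d)\max_{0\le k\le J}e_k$.
\end{cor}

The next theorem sharpens the small deviation principle of \cite{LHsd} in our setting. Using (K) alone would give an error $O(\log L)$, which is the size of the term we want to identify.

\begin{thm}\label{sd}
Let $w=M$, and let $I=[b,r]$ be a deterministic strip with $|b|,|r-L|\le3\log L$. Then
\[
\bE\,\up_{0,J}=-\frac{\gamma_\sigma H}{(r-b)^2}+o(\log L).
\]
\end{thm}

\subsection{The moving frame and the contact times}

In this subsection and in Section 6, $e_k$ refers to $w=M$. Put
\[
\Delta=(\log L)^{10},\qquad \epsilon_L=\exp\big(-(\log L)^{1/5}\big),\qquad R=\frac1J\sum_{k=0}^{J-1}e_k^2 .
\]
Note that $\Delta^j\epsilon_L\to0$ and $L^{c}\epsilon_L\to\infty$ for all $j,c>0$. Couple $M$ and $W$ as in (K), and define
\[
\Omega_0=\Big\{\max_{0\le k\le J}e_k\le(\log L)^3,\ \ \sup_{0\le t\le H}|M_t-\sigma_AW_t|\le(\log L)^2\Big\}.
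\]
By Lemma \ref{tail} and (K), $\bP(\Omega_0^c)\le L^{-20}$. All $o(\cdot)$ terms in quenched bounds are deterministic and uniform.

The \emph{frame} of a strip $I^0$ is the path $a$ with $a_{kn}=\up_{0,k}$ for $0\le k\le J$, computed with $w=M$ and $I=I^0$. It is linear between these times and constant outside $[0,H]$. When the walk is driven by $M-a$, we write
\[
\hq_{s,t}=e^{a_s-a_t}q_{s,t}.
\]

\begin{lem}\label{frame}
On $\Omega_0$ we have $|a_{(k+1)n}-a_{kn}|\le C(e_0+e_k)$. Lemma \ref{har} and Corollary \ref{glue} apply to $w=M-a$ with the $e_k$ of $M$. For $w=M-a$ and $I=I^0$, both $\up_{i,j}$ and $\lo_{i,j}$ are within $C(e_0R+e_i+e_j)$ of $a_{jn}-a_{in}$. In particular,
\begin{equation}\label{crude}
\sup_{0\le s\le t\le H}\ \sup_{x\in\R}\hq_{s,t}(x,\R)\le e^{o(\Delta)},\qquad \inf_{x\in D}\hq_{0,H}(x,D')\ge e^{-o(\Delta)}.
\end{equation}
\end{lem}

The \emph{left zone} is $(-\infty,4\Delta]$ and the \emph{right zone} is $[L-4\Delta,\infty)$. For the left zone and $t\ge n$ put
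\[
p_t^\pm=\bP\big(\vartheta B_s+\sigma_A(W_{t\pm s}-W_t)\ge-8\Delta\ \ \forall s\in[0,n/2]\,\big|\,W\big).
\]
For the right zone replace $W$ by $-W$. Fix $\delta\in(0,1/10)$.
\begin{itemize}
\item A time $t$ is \emph{calm} if $e_k\le\sqrt{\log L}$ whenever $|kn-t|\le4n$.
\item Block $k$ is \emph{regular} if $3\le k\le J-4$, all its times are calm, and for both zones the sum of $p_t^-p_t^+$ over the block is at most $e^{\sqrt{\log L}}$.
\item A time $t$ is a \emph{contact time} of a zone if it lies in a regular block and both $p_t^-$ and $p_t^+$ lie in $[L^{-\alpha-\delta},L^{-\alpha+\delta}]$.
\end{itemize}
It follows from the definitions that
\begin{equation}\label{count}
\text{each block contains at most }L^{2\alpha+2\delta+o(1)}\text{ contact times.}
\end{equation}
Let $\Gamma$ be the set of trajectories $(y_t)_{0\le t\le H}$ with the following three properties. Each zone is visited only at its contact times. The total number of visits to the zones is at most $L^\delta$. Visits to different zones are more than $3n$ apart.

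\begin{prop}\label{contact}
There is an event $\Omega_1\subset\Omega_0$ with $\bP(\Omega_1^c)\le C\epsilon_L$ on which $R\le C$, the times $0$ and $H$ are calm, and the following holds. Let $a$ be the frame of a strip, let $w=M-a$, and let $I$ be any corridor with $|b_t|,|r_t-L|\le2\Delta$. Then $\bQ_x(\Gamma)\ge\frac12$ for all $x\in D$.
\end{prop}

The \emph{widening} of a strip is the corridor obtained by moving each endpoint outwards by $\Delta$ at all times that are not contact times of the corresponding zone.

\begin{cor}\label{fine}
Let $I^0=[b,r]$ with $|b|,|r-L|\le3\log L$ and frame $a$. Let $w=M-a$, and let $I$ be either $I^0$ or its widening. On $\Omega_1$, \eqref{crude} holds and $\inf_{x\in D}\hq_{0,H}(x,D')\ge L^{-o(1)}$. Moreover, if $0\le s\le t\le H$ are both within $2n$ of calm times, then:

{\rm(i)} $\hq_{s,t}(x,\R)\le L^{o(1)}$ for all $x$.

{\rm(ii)} If $x$ is in a zone, $s$ is a contact time of that zone and $t\ge s+n$, then $\hq_{s,t}(x,\R)\le L^{-\alpha+\delta+o(1)}$.

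{\rm(iii)} If $y$ is in a zone and $t$ is a contact time of that zone, then $\hq_{t-n,t}(x,y)\le L^{-1-\alpha+\delta+o(1)}$ for all $x$. This stays true if only the wall on that side is imposed, and only before time $t$.
\end{cor}

\subsection{The proofs of the results of Sections 4.1 and 4.2}

\begin{proof}[Proof of Lemma \ref{tail}]
For $1\le j\le n$, cut the time interval into $O(j)$ pieces of length comparable to $n/j$. The steps are sub-Gaussian. So with probability at least $1-Cje^{-cj}$, the path oscillates by at most $L/100$ on every piece. Its polygonal interpolation then shows that $e_k\le Cj^2$. For $x\ge Cn^2$, take $f=w$ instead.
\end{proof}

\begin{proof}[Proof of Lemma \ref{har}]
Consider a time interval of length $n$ or $2n$ and a path $g$ on it with energy at most $C$. Let $T$ be driven by $w'$ and pinned to $g$ at both ends. Choose $f$ of energy at most $\mathsf e$ with $|f-w'|\le L/50$. Let $\flat$ denote subtraction of the chord, which does not increase the energy. Then
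\[
T-g=\vartheta B^\flat-(g-f)^\flat+(w'-f)^\flat ,
\]
and the last term is at most $L/25$ in absolute value. Shifting a symmetric set by a path of energy $E$ multiplies its probability by at least $e^{-E/2\vartheta^2}$, by the Cameron--Martin formula and Jensen's inequality. Hence
\begin{equation}\label{tube}
\bP(\|T-g\|_\infty\le L/10)\ge e^{-C\mathsf e}\,\bP(\|\vartheta B^\flat\|_\infty\le L/20)\ge e^{-C'\mathsf e}.
\end{equation}
For (b), take $g$ affine and multiply by the free transition density, which is at least $e^{-C\mathsf e}/L$.

For (a), the Markov property reduces us to $s=t-n$, $u=t+n$ and $x,y\in[-L,2L]$. The function
\[
z\mapsto q_{s,t}(x,z)q_{t,u}(z,y)/q_{s,u}(x,y)
\]
is the conditional density of $T_t$, and it is log-concave by (P). By (F), its mass above $0.6L$ can only decrease if we replace $x$ and $y$ by $-L$ and the intervals by $(-\infty,0.9L]$. Now apply \eqref{tube} to the tent function with values $-L,\,0.75L,\,-L$. It shows that this mass is at least $e^{-C\mathsf e}$. So the density is at least $e^{-C\mathsf e}/L$ at some point above $0.6L$. By symmetry the same holds at some point below $0.4L$. Log-concavity gives the bound on all of $D$.
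\end{proof}

\begin{proof}[Proof of Corollary \ref{glue}]
We use repeatedly that $Q_{k,k+1}(x,y)\le C/L$.

(i) The first bound, and the case $j-i\le2$, follow from Lemma \ref{har}(b). For $j-i\ge3$, apply (a) at times $(i+1)n$ and $(j-1)n$ to get
\[
Q_{i,j}(x,\R)\le e^{C(e_i+e_j)}L\inf_{z,z'\in D}Q_{i+1,j-1}(z,z').
\]
By (b), applied to the first and last blocks, the right side is at most $\exp(C(e_i+e_j)+\lo_{i,j})$.

(ii) For $1\le k\le J-2$ and $z,z'\in D$, (a) and (b) give
\[
Q_{0,J}(x,D')\le e^{Ce_k}L^2\,Q_{0,k}(x,z)\,q^\circ_{kn,(k+1)n}(z,z')\,Q_{k+1,J}(z',D').
\]
Integrate over $z,z'\in D$. We find that $T$ stays in $[L/4,3L/4]$ during block $k$ with $\bQ_x$-probability at least $e^{-Ce_k}$. For $k=0$ and $k=J-1$ the same follows from one application of (a). By (P), the function
\[
d\mapsto\log\bQ_x(b_t+d\le T_t\le r_t-d\text{ throughout block }k)
\]
is concave. It is $0$ at $d=0$ and at least $-Ce_k$ at $d=L/5$. This gives (ii).

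(iii) By (P), $\log Q_{0,J}(L/2,D')$ is concave in $(b,r)$. By (b) it lies in $[-C\sum_{k<J}e_k,0]$ whenever $b\le L/4$ and $r\ge3L/4$. So on strips it is Lipschitz with constant $C\max_k e_k$. By (i) it is within $C(e_0+e_J)$ of $\up_{0,J}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sd}]
Put $\ell=r-b$. By Lemma \ref{tail} and Corollary \ref{glue}(i), the expectations of $\up_{0,J}$, $\lo_{0,J}$ and $\Phi:=\log Q_{0,J}(L/2,D')$ differ by $O(1)$.

\emph{Step 1: the Gaussian environment $w=\sigma_AW$.} Let $\up^c$ and $\lo^c$ be the versions of $\up_{0,J}$ and $\lo_{0,J}$ in which the constraint is imposed at all real times. Apply sub- and superadditivity on consecutive intervals of length $H$. The law of large numbers, \eqref{gam} and Brownian scaling give
\[
\bE\lo^c\le-\gamma_\sigma H/\ell^2\le\bE\up^c .
\]
Since $\up_{0,J}\ge\up^c$, this gives the lower bound.

For the upper bound, enlarge the strip by $C\sqrt{\log L}$ on each side. If $C$ is large, then with probability $1-O(L^{-10})$ each of $\vartheta B$ and $\sigma_AW$ stays within $\frac C2\sqrt{\log L}$ of its polygonal interpolation on $[0,H]$. These events are independent of the values at integer times. So, outside an event of probability $O(L^{-10})$, we have $\lo_{0,J}\le\lo^c+\log2$, where $\lo^c$ refers to the enlarged strip. The proofs of Lemmas \ref{tail} and \ref{har}(b) work in continuous time and give $\|\lo^c\|_2\le CL$. Hence
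\[
\bE\lo_{0,J}\le-\gamma_\sigma H/\ell^2+O(\sqrt{\log L}).
\]
This proves the theorem in the Gaussian environment. In particular we may now assume $\sigma_A>0$.

\emph{Step 2: replacing one block.} Let $\mu$ be a log-concave probability density on $I$, and let $h:I\to[0,1]$ be log-concave. Put
\[
\lambda=1-\log\big(\mu(D)\inf_Dh\big),\qquad F(w)=\iint\mu(x)\,q_{0,2n}(x,y)\,h(y)\,dx\,dy .
\]
Let $w$ start at $0$ and have $n$ steps with the law of $M_1$, followed by $n$ steps with law $\mathcal N(0,\sigma_A^2)$. Let $w'$ have $2n$ such Gaussian steps. We claim that
\begin{equation}\label{one}
|\bE\log F(w)-\bE\log F(w')|\le C\lambda\,\frac{\log L}L,
\end{equation}
and that the left side is $o(\log L/L)$ uniformly over $\lambda\le\lambda_0$, for each fixed $\lambda_0$.

Couple $w$ and $w'$ by (K). Then $d=\|w-w'\|_\infty$ satisfies $\|d\|_4\le C\log L$. Put $\Lambda=\lambda+e(w,[0,2n])+e(w',[0,2n])$. Fix an integer $\nu$, and let $F_\nu\ge F$ be the version of $F$ in which the constraint is imposed only at the times $t_i=\lfloor in/\nu\rfloor$, $i\le2\nu$.

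By (P), $\log F$ and $\log F_\nu$ are concave functions of the path. By Lemma \ref{har}(b), they lie in $[-C\Lambda,0]$ at $w'$ and on the ball of radius $L/100$ around $w$. Therefore
\begin{equation}\label{lip}
|\log F(w)-\log F(w')|+|\log F_\nu(w)-\log F_\nu(w')|\le C\Lambda d/L,
\end{equation}
with $C$ independent of $\nu$. This proves \eqref{one}.

For the improvement, we approximate $\log F$ by an expression that is linear in $F$. With $U=F/F_\nu\in(0,1]$, write
\[
\log F=G-(U-1-\log U),\qquad G=\log F_\nu+F/F_\nu-1 .
\]
By \eqref{lip}, the values of $U-1-\log U$ at $w$ and $w'$ differ by at most
\[
C\max\big(1-U(w),1-U(w')\big)\,\Lambda d/L.
\]
We have $1-U\le e^{C\Lambda}(F_\nu-F)$. Also, $\bE(F_\nu-F)$ is at most the annealed probability, maximised over the starting point, that the walk leaves $I$ but is in $I$ at all times $t_i$. The extrema of Brownian motion have continuous laws, so by Donsker's theorem this probability tends to $0$ when $N\to\infty$ and then $\nu\to\infty$. Given $\varepsilon>0$, H\"older's inequality thus lets us fix $\nu$ so that this term contributes at most $\varepsilon\log L/L$.

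Next let $\varsigma\in[0,1]$ be a smooth function of $(w_{t_i}/L)_i$, equal to $1$ on $[-A,A]^{2\nu}$ and to $0$ outside $[-A-1,A+1]^{2\nu}$, with derivatives bounded independently of $A$. By \eqref{lip}, the values of $(1-\varsigma)G$ at $w$ and $w'$ differ by at most
\[
C_\nu\,\Lambda\,\frac dL\,\1_{\{\max(\|w\|_\infty,\|w'\|_\infty)\ge AL\}}.
\]
Fix $A$ so that this has mean at most $\varepsilon\log L/L$. For the rest of this step, constants depend on $\nu$, $A$ and $\lambda_0$.

It remains to treat $\varsigma G$. The function $F_\nu$ is an integral of Gaussian kernels with variances of order $L^2$. So it is a smooth function of $(w_{t_i}/L)_i$ with bounded derivatives, and it is bounded below on the support of $\varsigma$. Hence $\varsigma(\log F_\nu-1)$ and $\varphi=\varsigma/F_\nu$ have bounded derivatives too. Exchange the first $n$ steps one at a time and use Taylor's formula. The mean of $\varsigma(\log F_\nu-1)$ changes by $O(n/L^3)=O(1/L)$.

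The last term $\bE[\varphi F]$ is the $\mu$-average over $x$ of the annealed quantity
\begin{equation}\label{ann}
\bE\big[\varphi\,h(T_{2n});\ T_t\in I\ \forall t\le2n\ \big|\ T_0=x\big].
\end{equation}
Let $\rho=\beta^2/(1+\beta^2)$ and $S_t=(T_t,w_t-\rho T_t)$. The steps of $S$ are centred and have uncorrelated coordinates, and $\varphi$ is a smooth function of $(S_{t_i}/L)_i$. Let $\widetilde S$ be the planar Brownian motion with the same covariance. We show that, for both $w$ and $w'$, \eqref{ann} is within $O(\sqrt{\log L}/L)$ of its analogue for $\widetilde S$ with the constraint at all real times.

On $[n,2n]$ the steps are already Gaussian. With probability $1-O(1/L)$, the extrema over real and over integer times differ by $O(\sqrt{\log L})$. The former have densities $O(1/L)$. So imposing the constraint at real times on $[n,2n]$ costs $O(\sqrt{\log L}/L)$.

Now treat the intervals $[t_i,t_{i+1}]$ for $i=\nu-1,\dots,0$ in turn. Fix the values at $t_0,\dots,t_i$. Let $g(z)$ be the Brownian conditional expectation given these values, survival until $t_{i+1}$, and the value $z$ at $t_{i+1}$. It is the integral of a bounded function, depending smoothly on $z/L$, against the Dirichlet heat kernel of $I\times\R$ started from $z$ and run for a time of order $L^2$. So $g$ vanishes on the boundary, and its derivatives of order $j\le2$ are $O(L^{-j})$.

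Extend $g$ to $\R^2$ by odd reflections in the first coordinate. The extension is $C^1$ and satisfies the same bounds almost everywhere. Since the coordinates of $\widetilde S$ are independent, the reflection principle shows that the Brownian conditional expectation at time $t\in[t_i,t_{i+1}]$ is
\[
g_t(z)=\bE\, g(z+\widetilde S_{t_{i+1}}-\widetilde S_t).
\]
Its third derivatives are $O(L^{-2}(t_{i+1}-t)^{-1/2})$. Apply Taylor's formula, using second derivatives for the last step. It shows that $g_t(S_t)$ is a martingale up to errors whose sum is $O(1/L)$. When $T$ first leaves $I$, $|g_t(S_t)|$ is at most $C/L$ times the largest step, and the largest step has mean $O(\sqrt{\log L})$. By optional stopping, replacing $S$ by $\widetilde S$ on $[t_i,t_{i+1}]$ costs $O(\sqrt{\log L}/L)$. As $\varepsilon$ was arbitrary, the claim follows.

\emph{Step 3: summing over blocks.} Let $w^{(k)}$ have the steps of $M$ until time $kn$ and Gaussian steps afterwards. For $2\le k\le J-4$, condition on the steps outside $(kn,(k+2)n]$. Apply Step 2 with
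\[
\mu\propto Q_{0,k}(L/2,\cdot),\qquad h\propto Q_{k+2,J}(\cdot,D'),\qquad \sup_Ih=1 .
\]
These functions are log-concave by (P). Lemma \ref{har}(a) gives, for $z\in D$ and $x\in I$,
\[
Q_{0,k}(L/2,\R)\le e^{Ce_k}L\,Q_{0,k-1}(L/2,z),\qquad Q_{k+2,J}(x,D')\le e^{Ce_{k+2}}Q_{k+3,J}(z,D').
\]
Together with (b), this yields $\lambda\le C(e_k+e_{k+2})$. So $\lambda$ is uniformly integrable, and
\[
\bE\Phi(w^{(k+1)})-\bE\Phi(w^{(k)})=o(\log L/L)
\]
uniformly in $k$. For the five other values of $k$ the difference is $O(1)$. Indeed, by Corollary \ref{glue}(i), $\Phi$ is within $O(1)$ in $L^1$ of $\up_{0,k}+\up_{k+1,J}$, which does not depend on block $k$. Sum over $k$ and use Step 1.
\end{proof}

\begin{proof}[Proof of Lemma \ref{frame}]
For $w=M$, Corollary \ref{glue}(i) and sub- and superadditivity show that $\up_{i,j}$ and $\lo_{i,j}$ are within $C(e_0+e_i+e_j)$ of $a_{jn}-a_{in}$. They also give
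\[
0\ge d_k:=a_{(k+1)n}-a_{kn}\ge-C(e_0+e_k).
\]
On $\Omega_0$ the path $a$ thus varies by $o(L)$ over $4n$ steps, so the last sentence of Lemma \ref{har} applies.

Take a trajectory $y$ with values in $[-L,2L]$. Replacing $M$ by $M-a$ changes the logarithm of its density on block $k$ by
\[
-\frac{d_k}{\vartheta^2n}\Big[(y-M)_{(k+1)n}-(y-M)_{kn}\Big]-\frac{d_k^2}{2\vartheta^2n}.
\]
This is at most $Ce_0e_k^2/L$ in absolute value. The sum over blocks is at most $Ce_0R$, which proves the statement about $\up_{i,j}$ and $\lo_{i,j}$.

Finally, let $i=\lfloor s/n\rfloor+1$ and $j=\lfloor t/n\rfloor$. For every $x\in\R$,
\begin{equation}\label{round}
q_{s,t}(x,\R)\le e^{\up_{i,j}}\ \text{ if }i\le j,\qquad q_{s,t}(x,\R)\le1\ \text{ otherwise}.
\end{equation}
Since $e_0R\le(\log L)^9$ on $\Omega_0$, we get \eqref{crude}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{contact}]
\emph{Step 1: the environment.} The variables $p_t^-$ and $p_t^+$ are independent. By scaling, each has the law of
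\[
p=\bP(1+B_u+\beta W_u\ge0\ \forall u\le\tau\,|\,W),\qquad \tau=\vartheta^2n/(128\Delta^2)=L^{2+o(1)}.
\]
In particular $\bE p\le C\Delta/L$. The variable $p(1,1+\tau)$ is at least $\bP(B_1+\beta W_1\ge1|W)$ times an independent copy of $p$. Hence $\bE p^k\le L^{-2\psi(k)+o(1)}$. Since $2\psi(1\pm\varepsilon)=1\pm\alpha\varepsilon+o(\varepsilon)$, a small $\varepsilon$ gives
\begin{equation}\label{atyp}
\bE\big[p;\ p\notin[L^{-\alpha-\delta},L^{-\alpha+\delta}]\big]\le L^{\varepsilon(\alpha-\delta)}\bE p^{1+\varepsilon}+L^{-\varepsilon(\alpha+\delta)}\bE p^{1-\varepsilon}\le L^{-1-3\eta}
\end{equation}
for some $\eta=\eta(\delta)>0$.

Let $\Omega_1$ be the part of $\Omega_0$ on which the following hold.
\begin{itemize}
\item The times $0$ and $H$ are calm, and $R\le\bE R+1$.
\item At most $J\epsilon_L^2$ of the blocks $0,\dots,J-1$ are not regular.
\item For each zone, the sum of $p_t^-p_t^+$ over the times in regular blocks that are not contact times is at most $L^{1-\eta}$.
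\end{itemize}
The first condition fails with probability at most $\epsilon_L$. This follows from Lemma \ref{tail} and Chebyshev's inequality, as the $e_k$ have a finite range of dependence. By Lemma \ref{tail} and $\bE[p_t^-p_t^+]\le C\Delta^2/L^2$, the expected number of blocks that are not regular is at most $J\epsilon_L^3$. By \eqref{atyp}, the sum in the third condition has mean at most $C\Delta L^{1-3\eta}$. Markov's inequality gives $\bP(\Omega_1^c)\le C\epsilon_L$.

\emph{Step 2: estimates at a wall.} Let $t$ be in a regular block and let $y$ be in a zone. We claim that
\begin{equation}\label{wall}
q_{t,t+n}(y,\R)\le2p_t^+,\qquad \sup_xq_{t-n,t}(x,y)\le Cp_t^-/L .
\end{equation}
By symmetry, consider the left zone. A walk that starts from $y\le4\Delta$ and stays above $-2\Delta$ satisfies $\vartheta B_s+w_{t+s}-w_t\ge-6\Delta$ at integer times $s\le n/2$. Independently of this event, $\vartheta B$ stays within $\Delta$ of its polygonal interpolation with probability at least $\frac12$. On $\Omega_0$, the increments of $w$ and of $\sigma_AW$ over at most $n$ units of time differ by at most $\Delta$. This gives the first bound.

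For the second bound, the density at time $t-n/2$ is at most $C/L$. The integral over the position at that time is a survival probability for the time-reversed walk started from $y$. It is at most $2p_t^-$ by the same argument. This uses only the wall next to the zone, and only before time $t$.

\emph{Step 3: the conditioned walk.} Let $t$ be in a regular block $k$. Corollary \ref{glue}(i) gives
\[
\up_{0,k-1}+\up_{k+2,J}\le\lo_{0,J}+C\sqrt{\log L}.
\]
Each zone meets $I_t$ in an interval of length at most $6\Delta$. So \eqref{wall} and the Markov property give
\[
\bQ_x(T_t\text{ is in a given zone})\le L^{-1+o(1)}p_t^-p_t^+ .
\]
Hence the expected number of visits during regular blocks is at most $L^{o(1)}$. The expected number of those that occur outside contact times is at most $L^{-\eta+o(1)}$.

By Corollary \ref{glue}(ii), any given block contains a visit with probability at most $\Delta^2/L$. So a visit during a block that is not regular has probability at most $\Delta^2\epsilon_L^2\to0$.

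Finally, a visit to the left zone in block $i$ is a decreasing event, and a visit to the right zone in block $j$ is an increasing event. By (F), both occur with probability at most $\Delta^4/L^2$. The sum over $|i-j|\le4$ tends to $0$. Thus $\bQ_x(\Gamma)\to1$ uniformly.
\end{proof}

\begin{proof}[Proof of Corollary \ref{fine}]
Let a superscript $0$ refer to $I^0$. A trajectory of $\Gamma$ that stays in $I$ also stays in $I^0$. So Proposition \ref{contact} gives $\lo_{0,J}\le\lo^0_{0,J}+\log2$. Since $I\supset I^0$, superadditivity yields
\[
\lo^0_{i,j}\le\lo_{i,j}\le\lo^0_{0,J}-\lo^0_{0,i}-\lo^0_{j,J}+\log2 .
\]
By Lemma \ref{frame} and Corollary \ref{glue}(i), both $\up_{i,j}$ and $\lo_{i,j}$ are therefore within $C(\sqrt{\log L}+e_i+e_j)$ of $a_{jn}-a_{in}$. With \eqref{round} this gives \eqref{crude}, the lower bound on $\hq_{0,H}$, and (i).

Within distance $2n$ of a calm time, $a$ varies by $O(\sqrt{\log L})$. So (ii) and (iii) follow from (i) and \eqref{wall}.
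\end{proof}

\section{Proofs of Propositions \ref{speed} and \ref{expo}}

\begin{proof}[Proof of Proposition \ref{speed}]
Index the offspring variables by generation and rank, as in Lemma \ref{coup}. Under $\bP$ they are i.i.d.\ over generations. Let $V_{s,t}$ be the rightmost position at time $t$ of the system started at time $s$ from $N$ particles at $0$. Then $V_{0,t}\le V_{0,s}+V_{s,t}$ and $\bE|V_{0,t}|\le C_Nt$. Kingman's subadditive ergodic theorem applies.
\end{proof}

\begin{proof}[Proof of Proposition \ref{expo}]
Put $\rho=\beta^2/(1+\beta^2)$. Let $\Xi=\sqrt{1-\rho}\,B+\sqrt\rho\,W$, which is a standard Brownian motion, and let $\mathcal A_t=\{\Xi\ge0\text{ on }[1,t]\}$. Then $p(1,t)=\bP(\mathcal A_t|W)$ and $\bP(\mathcal A_t)\asymp t^{-1/2}$. Write $\Psi_t(k)=\log\bE[p(1,t)^k]$, a convex function of $k$.

(i) The FKG inequality for $B$ gives
\begin{equation}\label{fkg}
p(1,st)\ge p(1,s)\,p(s,st).
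\end{equation}
Both factors are increasing in $W$. The FKG inequality for $W$ and scaling then give $\Psi_{st}\ge\Psi_s+\Psi_t$. So $\psi$ exists and is concave, and $\psi(1)=\frac12$.

To prove differentiability, first impose the constraint at finitely many times only. Then $p=\bP(g'+\beta g\in A\,|\,g)$, where $g,g'$ are independent standard Gaussian vectors and $A$ is convex. The function $\mathcal V=-\log p$ is convex in $g$ by (P). Its gradient is $-\beta\bar g$, where $\bar g$ is the mean of $g'$ conditioned on $g'+\beta g\in A$. Jensen's inequality gives $e^{|\bar g|^2}\le e^{|\bar g|^2/2}/p$. Hence $|\nabla\mathcal V|^2\le2\beta^2\mathcal V$.

The Gaussian measure tilted by $p^k$ satisfies the Poincar\'e inequality with constant $1$ \cite{BL}. With the index $k$ denoting this measure, we get for $k\ge\frac12$
\[
\Psi''(k)=\mathrm{Var}_k\mathcal V\le2\beta^2\bE_k\mathcal V=-2\beta^2\Psi'(k)\le-4\beta^2\Psi(\tfrac12)\le-4\beta^2\Psi(1).
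\]
Thus $\Psi(1+\varepsilon)+\Psi(1-\varepsilon)-2\Psi(1)\le-4\beta^2\varepsilon^2\Psi(1)$ for $\varepsilon\le\frac12$. Let the finite set increase to a dense subset of $[1,t]$, and then let $t\to\infty$. We obtain
\[
0\le2\psi(1)-\psi(1+\varepsilon)-\psi(1-\varepsilon)\le2\beta^2\varepsilon^2 .
\]
So the concave function $\psi$ is differentiable at $1$.

(ii) Clearly $\alpha(0)=1$. Let $\mathcal H_t(\rho)$ be the relative entropy of the law of $W$ given $\mathcal A_t$ with respect to Wiener measure. It equals $\Psi_t'(1)-\Psi_t(1)$. By convexity $\Psi_t'(1)/\log t\to-\psi'(1)$, so
\[
\mathcal H_t(\rho)/\log t\to(1-\alpha)/2 .
\]
The function $p(1,t)$ is the image of $\1_{\mathcal A_t}$ under the Ornstein--Uhlenbeck operator with correlation $\sqrt\rho$. By the logarithmic Sobolev inequality \cite{G}, the operator with correlation $r$ multiplies entropy by at most $r^2$. Hence $\mathcal H_t(\rho)/\rho$ is nondecreasing in $\rho$ and is at most $\mathcal H_t(1)=-\log\bP(\mathcal A_t)$. It follows that $(1-\alpha)/\rho$ is nondecreasing and at most $1$.

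For the opposite bound, note that $\bE[W_s|\mathcal A_t]=\sqrt\rho\,\bE[\Xi_s|\mathcal A_t]\ge0$ for $s\in[1,t]$, and that $\bE[\Xi_1|\mathcal A_t]\le C$. As $s\to\infty$ and $t/s\to\infty$, the reflection principle shows that $\Xi_s/\sqrt s$ given $\mathcal A_t$ converges in law to a Bessel(3) process at time $1$. The limit has mean $\sqrt{8/\pi}$. Integration by parts and Fatou's lemma give
\[
\bE\Big[\int_1^ts^{-1/2}dW_s\,\Big|\,\mathcal A_t\Big]\ge\big(\sqrt{2\rho/\pi}-o(1)\big)\log t .
\]
Apply the entropy inequality to $y\int_1^ts^{-1/2}dW_s$, with $y>0$. It gives $(1-\alpha)/2\ge y\sqrt{2\rho/\pi}-y^2/2$. The best $y$ gives $1-\alpha\ge2\rho/\pi$. Since $(1-\alpha)/\rho$ is positive and nondecreasing, $\alpha$ is strictly decreasing.

It remains to let $\beta\to\infty$. Take $t=2^j$ and $s=2^i$ with $0\le i<j$. Condition on $(B,W)$ on $[s,2s]$. By the reflection principle on $[1,s]$ and on $[2s,t]$, the conditional probability of $\mathcal A_t$ is at most
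\[
Ct^{-1/2}\Big(1+s^{-1/2}\sup_{[s,2s]}|\Xi|\Big)^3\1_{\{\Xi\ge0\text{ on }[s,2s]\}},
\]
with $C$ independent of $\beta$. The Cauchy--Schwarz inequality and scaling give
\[
\bE[-\log p(s,2s)\,|\,\mathcal A_t]\le C\big(\bE[p(1,2)\log^2p(1,2)]\big)^{1/2}.
\]
Sum over $i$, and use \eqref{fkg} together with $-\Psi_t'(1)=\bE[-\log p(1,t)|\mathcal A_t]$. We find that $\alpha$ is at most a constant times the right side. This tends to $0$, because $p(1,2)\to\1_{\{\min_{[1,2]}W>0\}}$ almost surely as $\beta\to\infty$.
\end{proof}

\section{Proof of Theorem \ref{main}}

We locate a configuration $\xi$ in two ways:
\[
\Sigma(\xi)=\log\sum_{x\in\xi}e^x,\qquad \Pi(\xi)=\max\Big\{z:\sum_{x\in\xi}f_0(x-z)\ge1\Big\},
\]
where $f_0(x)=e^{\min(x,-0.4L)}\1_{\{x\ge-0.6L\}}$. Both quantities commute with translations and are increasing for $\preceq$. For a configuration of $N$ particles,
\begin{equation}\label{sand}
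\min\xi\le\Pi(\xi),\qquad \Pi(\xi)-0.6L\le\max\xi\le\Sigma(\xi)\le\max\xi+L .
\end{equation}
Let $\xi_t$ be the $N$-BRWre, and put $\ell_\pm=L+(1+2\alpha\pm8\delta)\log L$.

\begin{prop}\label{step}
Fix $\delta\in(0,1/10)$. For all large $N$ and every initial configuration $\xi_0$ of $N$ particles,
\begin{align}
\bE\big[\Sigma(\xi_H)-\Sigma(\xi_0)\big]&\le-\gamma_\sigma H/\ell_+^2+2\delta\log L,\label{U}\\
\bE\big[\Pi(\xi_H)-\Pi(\xi_0)\big]&\ge-\gamma_\sigma H/\ell_-^2-2\delta\log L.\label{Lw}
\end{align}
\end{prop}

In both proofs we choose a strip with frame $a$. We use the coordinate $Y(u)=X(u)-a_{|u|}+L$, and we give $u$ the \emph{weight} $e^{Y(u)-L}$. By Lemma \ref{mto}, the expected weight of the lineages that stay in a corridor is transported by the kernel $\hq$. One unit of weight at $y$ corresponds to $Ne^{-y}$ particles.

\begin{proof}[Proof of \eqref{U}]
Assume $\Sigma(\xi_0)=0$, so that the initial weight is $1$. Take the strip with
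\[
b=-(1+\alpha+4\delta)\log L,\qquad r=L+(\alpha+4\delta)\log L .
\]
Let $a$ be its frame and $I_t=[b_t,r_t]$ its widening. We first work under $\bP_\cL$ on $\Omega_1$.

Let $Z_t$ be the total weight of the particles of $\xi_t$ whose lineage has not been above the right wall at times $1,\dots,t$. Split these lineages according to the last time $s\ge1$ at which they were below the left wall, if there is one. There are only $N$ particles at time $s$, so those below $b_s$ have total weight at most $e^{b_s}$. Ignoring the selection after time $s$, we get
\begin{equation}\label{last}
\bE_\cL Z_t\le\sup_x\hq_{0,t}(x,\R)+\sum_{s=1}^te^{b_s}\sup_{x\le b_s}\hq_{s,t}(x,\R).
\end{equation}
By \eqref{crude}, $\bE_\cL Z_t\le e^{o(\Delta)}$ for all $t\le H$.

Suppose that $t$ is within $2n$ of a calm time. The times $s$ that are not left contact times contribute at most $He^{-\Delta+o(\Delta)}$ to \eqref{last}. For the contact times we use \eqref{count}, with Corollary \ref{fine}(ii) if $s\le t-n$ and Corollary \ref{fine}(i) if $s>t-n$. They contribute at most
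\[
L^{-1-\alpha-4\delta+o(1)}\big(L^{1+2\alpha+2\delta}L^{-\alpha+\delta}+L^{2\alpha+2\delta}\big)\le1,
\]
because $\alpha\le1$. Hence $\bE_\cL Z_t\le L^{o(1)}$ for such $t$.

Next we bound the expected number of particles that cross the right wall for the first time at time $t$. If $t$ is not a right contact time, this number is at most
\[
e^{L-r_t}e^{a_{t-1}-a_t}\bE_\cL Z_{t-1}\le e^{-\Delta+o(\Delta)}.
\]
If $t$ is a right contact time, Corollary \ref{fine}(iii) bounds it by
\[
\bE_\cL Z_{t-n}\;L^{-1-\alpha+\delta+o(1)}\int_r^\infty e^{L-y}dy\le L^{-1-2\alpha-3\delta+o(1)}.
\]
By \eqref{count}, a crossing by time $H$ has probability at most $L^{-\delta+o(1)}$. If there is no crossing, then $\Theta:=\Sigma(\xi_H)-a_H$ equals $\log Z_H$. Markov's inequality and the bound on $\bP(\Omega_1^c)$ give
\begin{equation}\label{U1}
\bP(\Theta>\delta\log L)\le C\epsilon_L .
\end{equation}

To control the exceptional event, repeat the argument on $\Omega_0$ with the strip $[-\Delta,L+\Delta]$, without widening, in its own frame $a^*$. By \eqref{crude} and \eqref{last}, $\bE_\cL Z_t\le e^{o(\Delta)}$ for all $t\le H$. A crossing therefore has probability at most $e^{-\Delta+o(\Delta)}$, and so does the event $\Sigma(\xi_H)>a_H^*+\Delta$. Corollary \ref{glue}(iii) gives $|a_H^*-a_H|\le\Delta^2/2$. Thus
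\begin{equation}\label{U2}
\bP(\Theta>\Delta^2)\le2L^{-20}.
\end{equation}

Finally, $\bE e^{\Sigma(\xi_H)}\le1$ and $0\le-a_H\le C\sum_{k<J}e_k$, so $\bE\Theta_+^2\le CL^2$. Together with \eqref{U1} and \eqref{U2}, this gives
\[
\bE\Theta\le\delta\log L+C\Delta^2\epsilon_L+CL^{-9}.
\]
Theorem \ref{sd} evaluates $\bE a_H$ and completes the proof.
\end{proof}

\begin{proof}[Proof of \eqref{Lw}]
Assume $\Pi(\xi_0)=0$. Delete the particles below $-0.6L$, move those above $-0.4L$ down to $-0.4L$, and delete more particles if needed. By Lemma \ref{coup}, we may thus start from at most $N$ particles with $Y$-coordinates $x_i\in D$ and total weight in $[1,2]$. Take the strip with
\[
b=-(1+\alpha-4\delta)\log L,\qquad r=L+(\alpha-4\delta)\log L,
\]
and let $a$ be its frame. We first work under $\bP_\cL$ on $\Omega_1$.

Let $\mathcal B$ be the BRWre without selection, killed when $Y$ leaves $[b,r]$. Let $\mathcal B'\subset\mathcal B$ be the system that keeps the $N$ rightmost children inside the strip at each step. By Lemma \ref{coup}, the $N$-BRWre dominates $\mathcal B'$. A particle $u\in\mathcal B$ belongs to $\mathcal B'$ unless, at some time $t$, at least $N$ other particles of $\mathcal B$ lie at or above $u_t$.

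Let $Z$ be the total weight of the particles of $\mathcal B$ at time $H$ whose trajectory lies in $\Gamma$ and ends in $D'$. Let $Z'$ be the part of $Z$ carried by particles outside $\mathcal B'$. By Proposition \ref{contact} and Corollary \ref{fine},
\begin{equation}\label{first}
\bE_\cL Z\ge L^{-o(1)}.
\end{equation}

Fix a trajectory $(y_s)\in\Gamma$ in the strip, and define
\[
\varrho_t^0(y)=\sum_ie^{x_i-L}\hq_{0,t}(x_i,y),\qquad \varrho_t^1(y)=C_0\sum_{s<t}e^{y_s-L}\hq_{s,t}(y_s,y).
\]
Consider a particle with this trajectory. The function $\varrho_t^0$ bounds the expected weight density of the descendants of the other initial particles. By Lemma \ref{mtt}, $\varrho_t^1$ bounds that of its relatives.

By \eqref{crude}, both functions have integral at most $e^{o(\Delta)}$. Moreover, the times $s$ at which $y_s$ is outside the right zone contribute at most $e^{-3\Delta}$ to $\int\varrho_t^1$.

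Now let $t=H$, or let $t+n$ be the time of a visit to the left zone. By the definition of $\Gamma$, every visit $s<t$ to the right zone is a contact time with $s\le t-n$. So Corollary \ref{fine}(i) and (ii) give
\begin{equation}\label{rel}
\int\varrho_t^0\le L^{o(1)},\qquad \int\varrho_t^1\le e^{-3\Delta}+L^\delta\,L^{\alpha-4\delta}\,L^{-\alpha+\delta+o(1)}\le L^{-2\delta+o(1)}.
\end{equation}
Different initial particles contribute independently to $Z$, and a particle in $D'$ has weight at most $e^{-L/2}$. Hence \eqref{rel} with $t=H$ gives
\begin{equation}\label{var}
\mathrm{Var}_\cL Z\le L^{-2\delta+o(1)}\,\bE_\cL Z .
\end{equation}

To estimate $Z'$, bound the indicator that $N$ other particles lie at or above $u_t$ by their number divided by $N$. This gives
\[
\bE_\cL Z'\le\bE_\cL Z\cdot\sup_{(y_s)}\ \sum_{t=1}^H\int_{y_t}^\infty e^{-y}\big(\varrho_t^0+\varrho_t^1\big)(y)\,dy,
\]
where the supremum is over the trajectories of $\Gamma$ in the strip. The range $y>4\Delta$ contributes at most $e^{-3\Delta}$ in total. The range $y\le4\Delta$ appears only at the visits $t$ to the left zone, and there are at most $L^\delta$ of those.

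Fix such a visit $t$. There is no visit to the right zone in $[t-n,t)$. So these values of $s$ contribute at most $e^{-b-3\Delta}$. All other terms pass through time $t-n$. By \eqref{rel} and Corollary \ref{fine}(iii), they contribute at most
\[
L^{o(1)}\,L^{-1-\alpha+\delta}\,e^{-b}=L^{-3\delta+o(1)}.
\]
Therefore
\begin{equation}\label{sel}
\bE_\cL Z'\le L^{-2\delta+o(1)}\,\bE_\cL Z .
\end{equation}

Put $z=\min(1,\bE_\cL Z/4)$. By \eqref{first}, \eqref{var} and \eqref{sel}, we have $Z-Z'\ge z$ with probability at least $1-L^{-2\delta+o(1)}$. Since $z\ge e^{-L/10}$, every particle counted in $Z-Z'$ satisfies $X-a_H-\log z\in[-0.6L,-0.4L]$. So $\Pi(\xi_H)\ge a_H+\log z$ on this event. With $\Theta:=a_H-\Pi(\xi_H)$, we again obtain \eqref{U1}.

Now repeat the argument on $\Omega_0$ with the strip $[5\Delta,L-5\Delta]$ in its own frame $a^*$. No trajectory in this strip visits a zone, so all of them are in $\Gamma$ and only \eqref{crude} is needed. We get $\bE_\cL Z\ge e^{-o(\Delta)}$, and \eqref{var} and \eqref{sel} hold with the factor $e^{-2\Delta}$. Hence $\Pi(\xi_H)\ge a_H^*-\Delta$ with probability at least $1-e^{-\Delta}$. By Corollary \ref{glue}(iii), \eqref{U2} holds again.

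Finally, compare with the system in which each particle keeps only its first child. This shows that $\Pi(\xi_H)$ is at least the smallest displacement among at most $N$ Gaussian walks with bounded drift. Since $a_H\le0$, we get $\bE\Theta_+^2\le CH^2$. Thus
\[
\bE\Theta\le\delta\log L+C\Delta^2\epsilon_L+CL^{-7},
\]
and Theorem \ref{sd} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Under $\bP$ the process $(\xi_t)$ is a time-homogeneous Markov chain, so Proposition \ref{step} can be iterated. Since $\bE\kappa_1(\vartheta)=\vartheta^2$, Proposition \ref{speed} gives $\bE[\max\xi_t]/t\to\vartheta(v_N-\vartheta)$. By \eqref{sand}, for all large $N$,
\[
-\frac{\gamma_\sigma}{\ell_-^2}-\frac{2\delta\log L}H\le\vartheta(v_N-\vartheta)\le-\frac{\gamma_\sigma}{\ell_+^2}+\frac{2\delta\log L}H .
\]
Here $H\sim L^3$ and
\[
\ell_\pm^{-2}=L^{-2}-2\big(1+2\alpha\pm8\delta+o(1)\big)L^{-3}\log L .
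\]
As $\delta$ is arbitrary, the expansion follows. The last assertion of the theorem follows from Proposition \ref{expo}(ii).
\end{proof}

\begin{thebibliography}{99}
\bibitem{BG} B\'erard, J. and Gou\'er\'e, J.-B. (2010) Brunet--Derrida behavior of branching-selection particle systems on the line. {\it Comm. Math. Phys.} {\bf 298}, 323--342.
\bibitem{BBS} Berestycki, J., Berestycki, N. and Schweinsberg, J. (2013) The genealogy of branching Brownian motion with absorption. {\it Ann. Probab.} {\bf 41}, 527--618.
\bibitem{BL} Brascamp, H. J. and Lieb, E. H. (1976) On extensions of the Brunn--Minkowski and Pr\'ekopa--Leindler theorems, including inequalities for log concave functions, and with an application to the diffusion equation. {\it J. Funct. Anal.} {\bf 22}, 366--389.
\bibitem{BD} Brunet, \'E. and Derrida, B. (1997) Shift in the velocity of a front due to a cutoff. {\it Phys. Rev. E} {\bf 56}, 2597--2604.
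\bibitem{BDMM06} Brunet, \'E., Derrida, B., Mueller, A. H. and Munier, S. (2006) Phenomenological theory giving the full statistics of the position of fluctuating pulled fronts. {\it Phys. Rev. E} {\bf 73}, 056126.
\bibitem{GHS} Gantert, N., Hu, Y. and Shi, Z. (2011) Asymptotics for the survival probability in a killed branching random walk. {\it Ann. Inst. Henri Poincar\'e Probab. Stat.} {\bf 47}, 111--129.
\bibitem{G} Gross, L. (1975) Logarithmic Sobolev inequalities. {\it Amer. J. Math.} {\bf 97}, 1061--1083.
\bibitem{J} Jaffuel, B. (2012) The critical barrier for the survival of branching random walk with absorption. {\it Ann. Inst. Henri Poincar\'e Probab. Stat.} {\bf 48}, 989--1009.
\bibitem{KR} Karlin, S. and Rinott, Y. (1980) Classes of orderings of measures and related correlation inequalities I. {\it J. Multivariate Anal.} {\bf 10}, 467--498.
\bibitem{KMT} Koml\'os, J., Major, P. and Tusn\'ady, G. (1976) An approximation of partial sums of independent RV's, and the sample DF. II. {\it Z. Wahrsch. Verw. Gebiete} {\bf 34}, 33--58.
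\bibitem{K} Kriechbaum, X. Tightness for branching random walk in time-inhomogeneous random environment. ArXiv:2205.11643.
\bibitem{LS} Lifshits, M. and Setterqvist, E. (2015) Energy of taut strings accompanying Wiener process. {\it Stochastic Process. Appl.} {\bf 125}, 401--427.
\bibitem{Lv} Lv, Y. (2019) Brownian motion between two random trajectories. {\it Markov Process. Related Fields} {\bf 25}, 359--377.
\bibitem{LH} Lv, Y. and Hong, W. (2022) On the barrier problem of branching random walk in a time-inhomogeneous random environment. ArXiv preprint.
\bibitem{LHsd} Lv, Y. and Hong, W. Quenched small deviation for the trajectory of a random walk with time-inhomogeneous random environment. ArXiv:2111.00268.
\bibitem{LH24} Lv, Y. and Hong, W. Asymptotic behavior for the quenched survival probability of a supercritical branching random walk in random environment with a barrier. ArXiv:2406.15150.
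\bibitem{Ma} Maillard, P. (2016) Speed and fluctuations of $N$-particle branching Brownian motion with spatial selection. {\it Probab. Theory Related Fields} {\bf 166}, 1061--1173.
\bibitem{M17} Mallein, B. (2017) Branching random walk with selection at critical rate. {\it Bernoulli} {\bf 23}, 1784--1821.
\bibitem{MM18} Mallein, B. and Mi{\l}o\'s, P. (2018) Brownian motion and random walk above quenched random wall. {\it Ann. Inst. Henri Poincar\'e Probab. Stat.} {\bf 54}, 1877--1916.
\bibitem{MM19} Mallein, B. and Mi{\l}o\'s, P. (2019) Maximal displacement of a supercritical branching random walk in a time-inhomogeneous random environment. {\it Stochastic Process. Appl.} {\bf 129}, 3239--3260.
\bibitem{P} Pemantle, R. (2009) Search cost for a nearly optimal path in a binary tree. {\it Ann. Appl. Probab.} {\bf 19}, 1273--1291.
\bibitem{Pr} Pr\'ekopa, A. (1973) On logarithmic concave measures and functions. {\it Acta Sci. Math. (Szeged)} {\bf 34}, 335--343.
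\end{thebibliography}
\end{document}
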